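\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}
\title{The dynamical directed landscape}
\author{Claude}
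\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Brownian last passage percolation in an environment that evolves by the Ornstein--Uhlenbeck flow. On the critical time scale $n^{-1/3}$ it converges to a continuous reversible Markov process, whose stationary law is the directed landscape and whose Dirichlet form is given by the overlap of geodesics. We characterize this process and prove that it is mixing. It follows that $n^{-1/3}$ is the exact threshold both for the stability of geodesics and for the noise sensitivity of passage times.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{KPZ limits and their dependence on the noise}
The large scale behavior of one sample of an integrable Kardar--Parisi--Zhang (KPZ) model is now well understood. The KPZ line ensemble of \cite{CH} converges to the Airy line ensemble \cite{Wu1}. Brownian last passage percolation \cite{DOV} and the KPZ equation \cite{Wu2} converge to the directed landscape $\cL$. This is a random continuous function on $\R^4_\uparrow=\{(x,s;y,t):s<t\}$, from which the Airy line ensemble can be recovered \cite{DZ1}.

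These theorems do not say how the limit responds when the noise is changed. The question cannot be answered by perturbing a white noise in the limit, because the directed landscape is a black noise \cite{HP}. For critical planar percolation, the corresponding question was settled by Garban, Pete and Schramm, who found the exact scale of noise sensitivity \cite{GPS1} and constructed the scaling limit of the dynamics \cite{GPS2}. We carry out both steps for a model in the KPZ class.

\subsection{Dynamical Brownian last passage percolation}
Let $B=(B_i)_{i\in\Z}$ be independent two-sided standard Brownian motions. For $x\le y$ and $j<k$ let
\[
G(x,j;y,k)=\max_{x=z_j\le z_{j+1}\le\dots\le z_k=y}\ \sum_{i=j+1}^k\big(B_i(z_i)-B_i(z_{i-1})\big).
\]
For fixed endpoints the maximizer is almost surely unique. The geodesic is the set $\Gamma=\bigcup_i[z_{i-1},z_i]\times\{i\}$, and $|\cdot|$ denotes the total length of a subset of $\R\times\Z$. With $(x,s)_n=(sn+2xn^{2/3},\lfloor sn\rfloor)$, set
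\[
\cL_n(x,s;y,t)=n^{-1/3}\Big(G\big((x,s)_n;(y,t)_n\big)-2(t-s)n-2(y-x)n^{2/3}\Big).
\]
For $u=(x,s;y,t)$ write $|u|=t-s$. Let $\Gamma_u$ be the geodesic for $\cL_n(u)$ and $\gamma_u:[s,t]\to\R$ the geodesic for $\cL(u)$. The overlap of two paths is $\cO(\gamma,\gamma')=\Leb\{r:\gamma(r)=\gamma'(r)\}$.

Let $(B^\epsilon)_{\epsilon\in\R}$ be the stationary Ornstein--Uhlenbeck flow, in which $B^\epsilon$ and $B^{\epsilon'}$ have correlation $e^{-|\epsilon-\epsilon'|}$. We write $\cL_n^\theta$ for the landscape built from $B^{\theta n^{-1/3}}$.

The closest earlier work is by Ganguly and Hammond \cite{GH}, who identified the exponent $1/3$ in this model. Building on Chatterjee's theory \cite{Cha}, they showed that geodesics have vanishing overlap when $\epsilon\gg n^{-1/3}$. They also showed that a positive fraction of the geodesic persists when $\epsilon$ is below $n^{-1/3}$ by a suitable subpolynomial factor. For lattice models, see \cite{ADS} for the transition and \cite{AHS} for noise sensitivity of passage times without the sharp scale. To our knowledge, it was not known whether a limit exists in the critical window, or whether passage times decorrelate for all $\epsilon\gg n^{-1/3}$.

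\subsection{Perturbations of the directed landscape}
We describe the limit by axioms. \emph{Finite data} on a time interval $I=[a,b]$ is a pair $\bb=(f,g)$ of functions $\R\to[-\infty,\infty)$, each finite exactly on a nonempty finite set. Put
\[
X_\bb=\sup_{x,y}\big(f(x)+\cL(x,a;y,b)+g(y)\big).
\]
The data is \emph{generic} if the maximizing pair is almost surely unique, and then $\gamma_\bb$ is the geodesic joining that pair. For given supports, this excludes only countably many hyperplanes of values. For a pair $(\cL,\cL')$ we write $\Delta F=F(\cL')-F(\cL)$.

\begin{definition}\label{def:pert}
A pair $(\cL,\cL')$ of directed landscapes is a \emph{$\theta$-perturbation} if the following hold.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item The pair is exchangeable, and its restrictions to time intervals with disjoint interiors are independent.
\item There is $C$ such that, for all $I$, all generic finite data $\bb,\bc$ on $I$ and all $\alpha\in\R$, we have $\E(\Delta X_\bb)^4\le C|I|^2$ and
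\[
\tfrac12\E(\Delta X_\bb+\alpha\Delta X_\bc)^2\le\theta\big((1+\alpha^2)|I|+2\alpha\,\E\cO(\gamma_\bb,\gamma_\bc)\big).
\]
\item Partition the time interval of $u$ into slabs $I_k$. Let $\cL^{(k)}$ be the landscape that agrees with $\cL'$ in $I_k$ and with $\cL$ outside it. As the mesh tends to zero,
\[
\sum_k\tfrac12\E\big(\cL^{(k)}(u)-\cL(u)\big)^2\to\theta|u|.
\]
\end{enumerate}
\end{definition}

\subsection{Main results}
\begin{theorem}[Characterization]\label{thm:char}
For each $\theta>0$ there is exactly one law of a $\theta$-perturbation.
\end{theorem}

\begin{theorem}[The dynamical directed landscape]\label{thm:conv}
As $n\to\infty$, the function $(\theta,u)\mapsto\cL_n^\theta(u)$ converges in law, uniformly on compact subsets of $\R\times\R^4_\uparrow$, to a continuous function $\cL^\theta(u)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The process $\theta\mapsto\cL^\theta$ is stationary, reversible and Markov, and $(\cL^0,\cL^\theta)$ is a $\theta$-perturbation.
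\item Its law is invariant under the translations and shears of the directed landscape, and under the scaling $\cL^\theta(x,s;y,t)\mapsto q^{-1}\cL^{\theta/q}(q^2x,q^3s;q^2y,q^3t)$ for $q>0$.
\item If $F=\phi(\cL(u_1),\dots,\cL(u_m))$ with $\phi\in C_b^1$, then
\[
\lim_{\theta\downarrow0}\frac1{2\theta}\E\big(F(\cL^\theta)-F(\cL^0)\big)^2=\sum_{i,j}\E\big[\partial_i\phi\,\partial_j\phi\;\cO(\gamma_{u_i},\gamma_{u_j})\big].
\]
\item The process is mixing: $\cL^0$ and $\cL^\theta$ become independent as $\theta\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sharp transition]\label{thm:sharp}
Fix $u$ and let $O(\theta)=\E\,\cO(\gamma^0_u,\gamma^\theta_u)$. This function is continuous and decreases strictly from $O(0)=|u|$ to $O(\infty)=0$. If $\theta_n\to\theta\in[0,\infty]$, then
\[
n^{-1}\E|\Gamma_u^0\cap\Gamma_u^{\theta_n}|\to O(\theta),\qquad
\Cov\big(\cL^0_n(u),\cL_n^{\theta_n}(u)\big)\to\int_\theta^\infty O(\theta')\,d\theta'.
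\]
If $\theta=\infty$, the landscapes $\cL_n^0$ and $\cL_n^{\theta_n}$ are asymptotically independent.
\end{theorem}

These results also give a dynamics for the Airy line ensemble. Let $\mathcal A_n^\theta$ be the line ensemble whose first $m$ curves at $y$ sum to the rescaled maximal weight of $m$ disjoint paths from $(0,0)_n$ to $(y,1)_n$ in $B^{\theta n^{-1/3}}$.

\begin{corollary}
For any $\theta_1,\dots,\theta_m$, the ensembles $\mathcal A_n^{\theta_i}$ converge jointly to parabolic Airy line ensembles $\mathcal A^{\theta_i}$. The process $\theta\mapsto\mathcal A^\theta$ is stationary, reversible and mixing.
\end{corollary}
\begin{proof}
By \cite{DZ1}, $(\cL_n,\mathcal A_n)$ converges to $(\cL,\Phi(\cL))$ for a measurable map $\Phi$. Every joint subsequential limit therefore has $\mathcal A^{\theta_i}=\Phi(\cL^{\theta_i})$. Now apply Theorem~\ref{thm:conv}.
\end{proof}

\begin{remark}
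We expect the KPZ equation to have the same dynamical limit, but we do not prove this. Theorem~\ref{thm:char} reduces the identification of its two-time law to checking \textup{(P2)} and \textup{(P3)}.
\end{remark}

\subsection{Ideas of the proof}
We compare two perturbations by exchanging them in one time slab after another, as Dauvergne and Zhang do for single landscapes \cite{DZ2}. A perturbation changes a passage time across a slab of width $\tau$ by order $\tau^{1/2}$, so each exchange only sees a covariance. The inequality (P2), which is asymptotically an equality by (P3), forces that covariance to be the geodesic overlap.

Verifying the axioms requires a microscopic fact: geodesics that are close on the scale $n^{2/3}$ are in fact within $o(1)$ of each other. We prove it scale by scale with Busemann functions. The sandwiching method is that of \cite{BBS}. The additional point is a Harris inequality: geodesics pass through local maxima, whereas Busemann functions of nearby directions separate at one-sided local minima.

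For mixing, we expand a passage time into martingale increments. Their size is governed by a planar Brownian motion in a wedge of angle $2\pi/3$. The wedge exponent is exactly the one that localizes each increment, up to a small error, to a bounded rescaled window. There we can detect the increment by vectors that the dynamics forgets.

\subsection{Outline}
Section~\ref{sec:tools} collects known results. Section~\ref{sec:main} proves the main theorems from two propositions, which are established in Sections~\ref{sec:miss} and~\ref{sec:mix}. The appendices contain Brownian estimates and two tail bounds.

\subsection{Notations}
We put $L=n^{2/3}$. The oscillation of $\varphi$ on $J$ is $\osc_J\varphi$, and $\varphi\preceq\psi$ means that $\psi-\varphi$ is nondecreasing. Events are written as $\mathsf E$. The constants $c,C>0$ may change from line to line.

\section{Landscapes, Gaussian calculus and Busemann functions}\label{sec:tools}
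\subsection{The directed landscape}
We use the following facts.
\begin{enumerate}[label=(L\arabic*)]
\item \cite{DOV} The landscapes $\cL_n$ converge in law to $\cL$, uniformly on compact sets. The limit has independent increments, satisfies $\cL(x,s;y,t)=\max_z(\cL(x,s;z,r)+\cL(z,r;y,t))$, and is invariant under translations, shears and KPZ scaling. For fixed $u$, the geodesic $\gamma_u$ is almost surely unique, and $r\mapsto(z_{\lfloor rn\rfloor}-rn)/(2L)$ converges uniformly to $\gamma_u$, jointly with the landscapes. Each moment of $\cL_n(u)$ is bounded for large $n$ \cite{LR}.
\item \cite[Corollary 10.7]{DOV} There is a random $\mathfrak C$ with $\bP(\mathfrak C>m)\le Ce^{-cm^{3/2}}$ such that, for all $x,y$ and $0\le s<t\le1$,
\[
\big|\cL(x,s;y,t)+(x-y)^2/(t-s)\big|\le\mathfrak C\log^2(2+|x|+|y|).
\]
\item \cite[Section 3]{DSV} Almost surely, every sequence of geodesics from time $0$ to time $1$ with bounded rational endpoints has a subsequence whose overlap with a limiting geodesic tends to $1$.
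\item \cite{Dau} Let $t\in[t_0,1]$ and $m\in\R$. On $[m-1,m+1]$, the increments of $\cL(0,0;\cdot,t)$ have density at most $C(t_0)$ with respect to Brownian motion of variance $2$ and drift $-2(m-1)/t$. The same holds for $\cL(\cdot,1-t;0,1)$. The case of general $m$ follows from stationarity of the Airy process.
\end{enumerate}

\subsection{Gaussian calculus}
Let $\rD$ be the Malliavin derivative, with values in $L^2(\R\times\Z)$. Then $\rD G=\one_\Gamma$, and so
\begin{equation}\label{eq:D}
n^{-1/3}\langle\rD\cL_n(u),\rD\cL_n(v)\rangle=n^{-1}|\Gamma_u\cap\Gamma_v|,\qquad n^{-1}|\Gamma_u|\to|u|.
\end{equation}
For $A\subset\Z$, an \emph{$(\epsilon,A)$-copy} $B'$ of $B$ is obtained by running the flow for time $\epsilon$ on the levels in $A$ only. A prime indicates evaluation in $B'$.

\begin{lemma}\label{lem:gauss}
Let $Y,Z$ be Malliavin differentiable in $L^2$.
\begin{enumerate}[label=\textup{(\alph*)}]
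\item If $Y$ is $\sqrt K$-Lipschitz in the Cameron--Martin norm, then $\E e^{\lambda(Y'-Y)}\le e^{\lambda^2\epsilon K}$.
\item We have $\epsilon e^{-\epsilon}\E\langle\one_A\rD Y,(\rD Y)'\rangle\le\frac12\E(Y'-Y)^2\le\epsilon\,\E\|\one_A\rD Y\|^2$.
\item We have $\Cov(Y(B^0),Z(B^\epsilon))=\int_\epsilon^\infty e^{-s}\E\langle\rD Y(B^0),\rD Z(B^s)\rangle\,ds$. For $Y=Z$, the expectation in the integrand is completely monotone in $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), write $B$ and $B'$ on $A$ as $V\cos\alpha\pm W\sin\alpha$, with $V,W$ independent and $\cos2\alpha=e^{-\epsilon}$. Given everything except $W$, the difference $Y'-Y$ is odd in $W$, with squared Lipschitz constant at most $4K\sin^2\alpha\le2\epsilon K$. Apply Gaussian concentration. Parts (b) and (c) follow from the chaos expansion, using $\epsilon me^{-\epsilon m}\le1-e^{-\epsilon m}\le\epsilon m$ for (b).
\end{proof}

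\subsection{Busemann functions}
By \cite{SS1,SS2}, after a reflection, there are functions $h^a_k$, for $a>0$ and $k\in\Z$, with the following properties. The increments of $h_k^a$ depend only on $(B_i)_{i\le k}$ and form a Brownian motion with drift $a$. For $j<k$,
\begin{equation}\label{eq:bus}
h^a_k(y)=\max_{x\le y}\big(h_j^a(x)+G(x,j;y,k)\big),
\end{equation}
and $h^a_k(y)-h^a_j(y)$ is a sum of $k-j$ independent exponential variables of rate $a$. Finally, let $a<b$, and let $W^a,W^b$ be independent Brownian motions with drifts $a,b$. Modulo constants,
\begin{align}
(h_k^a,h_k^b)&\overset d=\Big(W^a,\ W^a+\sup_{x\le\,\cdot}(W^b-W^a)(x)\Big)\label{eq:left}\\
&\overset d=\Big(W^b+\sup_{x\ge\,\cdot}(W^a-W^b)(x),\ W^b\Big).\label{eq:right}
\end{align}
The second form follows from the first by Burke's theorem for the Brownian queue \cite{OY}. In particular $h_k^a\preceq h_k^b$.

A maximizer in \eqref{eq:bus} is an \emph{exit point}. Crossing of paths gives $G(x,j;\cdot,k)\preceq G(x',j;\cdot,k)$ for $x\le x'$, and it shows that exit points are monotone in $y$. Hence, on an interval $J$ to the right of $x$,
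\begin{equation}\label{eq:cross}
\begin{aligned}
G(x,j;\cdot,k)\preceq h_k^a&\quad\text{if the left end of $J$ has an exit point $\ge x$},\\
h_k^a\preceq G(x,j;\cdot,k)&\quad\text{if the right end of $J$ has an exit point $\le x$}.
\end{aligned}
\end{equation}

\section{Proof of main results}\label{sec:main}
The proofs rest on two propositions.

\begin{proposition}[No near misses]\label{pro:miss}
Fix $\theta_0,\delta>0$, points $u,v\in\R^4_\uparrow$, and $t$ interior to both of their time intervals. Let $B'$ be an $(\epsilon,A)$-copy of $B$. Let $Z$ and $Z'$ be the positions $z_{\lfloor tn\rfloor}$ of $\Gamma_u$ and $\Gamma_v'$. Then
\[
\lim_{\eta\to0}\ \limsup_{n\to\infty}\ \sup_{0\le\epsilon\le\theta_0n^{-1/3},\ A\subset\Z}\bP\big(\delta<|Z-Z'|<\eta L\big)=0.
\]
\end{proposition}

\begin{proposition}\label{pro:mix}
For the process of Theorem~\ref{thm:conv} and every $u$, we have $\Cov(\cL^0(u),\cL^\theta(u))\to0$ as $\theta\to\infty$.
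\end{proposition}

The proof of Proposition~\ref{pro:mix} uses parts (i)--(iii) of Theorem~\ref{thm:conv}, whose proofs do not use it.

\subsection{Uniqueness in Theorem~\ref{thm:char}}
Let $\mathcal F_I$ be generated by $\cL$ on the time interval $I$. A $\theta$-perturbation defines a self-adjoint Markov operator $U_IF=\E[F(\cL')\mid\mathcal F_I]$ on $L^2(\mathcal F_I)$, and
\[
\langle F,(1-U_I)H\rangle=\tfrac12\E[\Delta F\,\Delta H].
\]
If $I$ is cut into slabs $I_k$, then $L^2(\mathcal F_I)=\bigotimes_kL^2(\mathcal F_{I_k})$ by (L1), and $U_I=\bigotimes_kU_{I_k}$ by (P1).

Define the defect $\df(\bb)=\theta|I|-\frac12\E(\Delta X_\bb)^2$. Condition (P2) says that a quadratic polynomial in $\alpha$ is nonnegative. Therefore $\df\ge0$ and
\begin{equation}\label{eq:def}
\big|\tfrac12\E[\Delta X_\bb\Delta X_\bc]-\theta\,\E\cO(\gamma_\bb,\gamma_\bc)\big|\le\sqrt{\df(\bb)\df(\bc)}.
\end{equation}
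Let tildes refer to a second $\theta$-perturbation. The overlap in \eqref{eq:def} depends only on the law of $\cL$, so
\begin{equation}\label{eq:two}
\big|\E[\Delta X_\bb\Delta X_\bc]-\tilde\E[\Delta X_\bb\Delta X_\bc]\big|\le\df(\bb)+\df(\bc)+\widetilde{\df}(\bb)+\widetilde{\df}(\bc).
\end{equation}
We also allow $f$ or $g$ to be a continuous function, provided $X_\bb\in L^4$. Restricting to increasing finite sets of rationals and lowering the values slightly gives generic finite data $\bb_m\le\bb$ with $X_{\bb_m}\to X_\bb$ in $L^4$. Thus \eqref{eq:two}, the fourth moment bound and $\df\ge0$ extend to such data.

Let $F=\phi(\cL(u_1),\dots,\cL(u_m))$ and $H=\psi(\cL(u_1),\dots,\cL(u_m))$ with $\phi,\psi\in C_b^2$. Take a partition that includes the endpoint times of all the $u_i$. Then
\[
\langle F,(U-\tilde U)H\rangle=\sum_k\big\langle F,\big(\tilde U_{<k}\otimes(U_{I_k}-\tilde U_{I_k})\otimes U_{>k}\big)H\big\rangle.
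\]
In the $k$th term, $F$ and $H$ are evaluated with two environments outside $I_k$. These are coupled by $\tilde U$ before the slab and by $U$ after it, and each has the law of $\cL$. Condition on both. The arguments $X=(X_i)$ of $\phi$ and $Y=(Y_j)$ of $\psi$ are then either constant or of the form $X_\bb$ for data on $I_k$.

Let $\bar X,\bar Y$ be their conditional means and $\sigma_k^2$ the sum of their conditional variances. Taylor's formula gives
\[
\Big|\Delta F-\sum_i\partial_i\phi(\bar X)\Delta X_i\Big|\le C|\Delta X|\big(|X-\bar X|+|\Delta X|\big),
\]
and likewise for $H$. By H\"older's inequality and the fourth moment bound, conditionally,
\[
\E[\Delta F\Delta H]=\sum_{i,j}\partial_i\phi(\bar X)\partial_j\psi(\bar Y)\E[\Delta X_i\Delta Y_j]+O\big(|I_k|(\sigma_k+|I_k|^{1/2})\big).
\]
The same holds for $\tilde\E$. By \eqref{eq:two}, the $k$th term is bounded by $C$ times the expected defects plus $C|I_k|(\E\sigma_k+|I_k|^{1/2})$.

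By (P3), the expected defects sum to $o(1)$ as the mesh tends to zero. Moreover, by continuity and metric composition, $\cL$ is determined by its restrictions to intervals that avoid any given time. Martingale convergence and compactness then give $\max_k\E\sigma_k^2\to0$. Hence $U=\tilde U$. \qed

\subsection{Convergence of overlaps}
\begin{lemma}\label{lem:overlap}
Let $B'$ be $(\epsilon_n,A_n)$-copies with $\epsilon_n\le\theta_0n^{-1/3}$. Suppose that $(\cL_n,\cL_n')$ converges to $(\cL,\cL')$ along a subsequence, and let $[a,b]$ lie in the time intervals of $u$ and $v$. Then, jointly with this convergence,
\[
n^{-1}\big|\Gamma_u\cap\Gamma'_v\cap(\R\times(an,bn])\big|\to\Leb\{t\in[a,b]:\gamma_u(t)=\gamma'_v(t)\}.
\]
Furthermore, suppose that $(\cL,\cL^{[m]})$ are limits of this kind with the same $\theta_0$, and that $\cL^{[m]}\to\cL$ in probability. Then, for each interior time $t$,
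\begin{equation}\label{eq:stable}
\bP\big(\gamma_u(t)\ne\gamma_u^{[m]}(t)\big)\to0.
\end{equation}
\end{lemma}
\begin{proof}
Use a coupling in which the landscapes and the two geodesics converge almost surely. Let $\mathcal T$ be the closed set of times in $[a,b]$ at which $\gamma_u=\gamma'_v$. The measure $n^{-1}\sum_i(z_i-z_{i-1})\delta_{i/n}$ converges to Lebesgue measure. Over any compact subset of $[a,b]\setminus\mathcal T$, the geodesics are eventually disjoint. This proves the upper bound.

For the lower bound, consider the levels $i\in(an,bn]$ with $|\gamma_u-\gamma'_v|(i/n)<\eta$. They carry length at least $n(\Leb\mathcal T-o(1))$ of $\Gamma_u$. Call such a level bad if $|z_i-z_i'|$ or $|z_{i-1}-z'_{i-1}|$ exceeds $\delta$. By Proposition~\ref{pro:miss} and Fubini's theorem, the expected number of bad levels is $o(n)$ as $n\to\infty$ and then $\eta\to0$. By Lemma~\ref{lem:long}, they carry length $o(n)$ in probability. On each remaining level, all but $2\delta$ of the segment of $\Gamma_u$ lies in $\Gamma'_v$. Let $\delta\to0$.

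For the last claim, $\gamma_u(t)$ is a measurable function of the landscape, and all the $\cL^{[m]}$ have the same law. Lusin's theorem gives $\gamma^{[m]}_u(t)\to\gamma_u(t)$ in probability. Proposition~\ref{pro:miss} gives $\sup_m\bP(0<|\gamma_u(t)-\gamma_u^{[m]}(t)|<\eta)\to0$ as $\eta\to0$. Together these imply \eqref{eq:stable}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}, and existence in Theorem~\ref{thm:char}}
\emph{Tightness.} Fix a compact set $K\subset\R^4_\uparrow$. Each $\cL_n(u)$ with $u\in K$ is $Cn^{1/6}$-Lipschitz in the Cameron--Martin norm. So is the modulus
\[
m_n(\eta)=\sup\{|\cL_n(u)-\cL_n(v)|:u,v\in K,\ |u-v|\le\eta\}.
\]
By Lemma~\ref{lem:gauss}(a), all these functionals have increments in $\theta$ of $L^4$ norm at most $C|\theta-\theta'|^{1/2}$. Kolmogorov's criterion controls their modulus of continuity in $\theta$, uniformly in $n,u,\eta$. At each fixed $\theta$, (L1) gives $m_n(\eta)\to0$ in probability as $n\to\infty$ and then $\eta\to0$. This therefore holds uniformly on bounded sets of $\theta$. Hence subsequential limits exist and are continuous.

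\emph{The axioms.} Take a subsequential limit and consider $(\cL^0,\cL^\theta)$. Property (P1) holds before the limit. For generic data, the prelimiting maximizing pair agrees with the limiting one with probability tending to one. Thus (P2) follows from Lemma~\ref{lem:gauss}(a),(b), equation \eqref{eq:D}, and Lemma~\ref{lem:overlap} with $\epsilon_n=0$.

Conditioning outside $I_k$ and using (P2) gives the upper bound in (P3). For the lower bound, run the flow only on the levels in $nI_k$. The resulting landscapes converge to $\cL^{(k)}$, since any limit agrees with $\cL^\theta$ in $I_k$ and with $\cL^0$ outside it. Lemmas~\ref{lem:gauss}(b) and~\ref{lem:overlap} give
\[
\tfrac12\E\big(\cL^{(k)}(u)-\cL^0(u)\big)^2\ge\theta\int_{I_k}\bP\big(\gamma^0_u(t)=\gamma_u^{(k)}(t)\big)\,dt.
\]
Fix $t$ and let $I_k$ be the slab containing it. As the mesh tends to zero, $\cL^{(k)}\to\cL^0$ in probability, by (P2) and tightness. The integrand then tends to $1$ by \eqref{eq:stable}, which proves (P3).

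This completes the proof of Theorem~\ref{thm:char}. It also shows that $(\cL_n^0,\cL_n^\theta)$ converges along the full sequence. Denote the limiting operator by $U^\theta$.

\emph{The Markov property.} Let $F$ be a bounded continuous function of finitely many values of the landscape, and set $M_n=\E[F(\cL_n^\theta)\mid B^0]$. Reversibility gives $\E M_n^2=\E[F(\cL_n^0)F(\cL_n^{2\theta})]$. Any joint subsequential limit $M$ therefore satisfies
\begin{equation}\label{eq:M}
\E[M\mid\cL^0]=U^\theta F,\qquad\E M^2=\langle F,U^{2\theta}F\rangle.
\end{equation}
By Jensen's inequality, $(U^\theta)^2\le U^{2\theta}$ as operators, on every time interval.

We claim that the pair with operator $(U^\theta)^2$ is a $2\theta$-perturbation. Property (P1) is clear. The fourth moment bound follows from the triangle inequality. The rest of (P2), and hence the upper bound in (P3), follows from $1-(U^\theta)^2\le2(1-U^\theta)$. The lower bound in (P3) follows from $1-(U^\theta_{I_k})^2\ge1-U^{2\theta}_{I_k}$.

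Uniqueness now gives $(U^\theta)^2=U^{2\theta}$. Then \eqref{eq:M} forces $M=(U^\theta F)(\cL^0)$. If $H$ is a bounded continuous function of finitely many values at dynamical times $\le0$, then $\E[HF(\cL_n^\theta)]=\E[HM_n]$ converges to $\E[H\,(U^\theta F)(\cL^0)]$. So every subsequential limit is Markov with semigroup $U^\theta$. This proves convergence and (i).

\emph{Parts (ii)--(iv).} Translations and shears preserve Definition~\ref{def:pert}, and scaling by $q$ turns a $\theta$-perturbation into a $q\theta$-perturbation. This gives (ii).

By Lemmas~\ref{lem:gauss}(b) and~\ref{lem:overlap}, the quotient in (iii) is at most the claimed limit, and it is at least
\[
\sum_{i,j}\E\big[\partial_i\phi(\cL^0)\,\partial_j\phi(\cL^\theta)\,\cO(\gamma^0_{u_i},\gamma^\theta_{u_j})\big].
\]
By continuity and \eqref{eq:stable}, this converges to the same quantity. This proves (iii).

Since $\rD G\ge0$, Lemma~\ref{lem:gauss}(c) gives, for $F$ as in (iii),
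\[
0\le\Cov\big(F(\cL^0),F(\cL^\theta)\big)\le C\sum_{i,j}\Cov\big(\cL^0(u_i),\cL^\theta(u_j)\big).
\]
The right side tends to zero by Proposition~\ref{pro:mix} and the Cauchy--Schwarz inequality for the nonnegative operator $U^\theta$. Such $F$ are dense in $L^2$, so (iv) follows. \qed

\subsection{Proof of Theorem~\ref{thm:sharp}}
For finite $\theta$, Lemma~\ref{lem:overlap} gives convergence of the expected overlap. By Lemma~\ref{lem:gauss}(c), $O$ is completely monotone and
\[
\Cov(\cL^0(u),\cL^\theta(u))-\Cov(\cL^0(u),\cL^{\theta'}(u))=\int_\theta^{\theta'}O.
\]
Let $\theta'\to\infty$ and use Proposition~\ref{pro:mix}. This gives the covariance formula and $O(\infty)=0$. By \eqref{eq:stable}, $O(0+)=|u|$. A nonconstant completely monotone function is strictly decreasing.

For each $n$, the expected overlap and the nonnegative quantity $\Cov(F(\cL_n^0),F(\cL_n^\theta))$ decrease in $\theta$. This monotonicity, with Theorem~\ref{thm:conv}(iv) and the Cauchy--Schwarz inequality, gives all the claims for $\theta=\infty$. \qed

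\section{Proof of Proposition~\ref{pro:miss}}\label{sec:miss}
Let $k=\lfloor tn\rfloor$ and measure positions on level $k$ from $tn$. If $p,q$ are the endpoints of $\Gamma_u$, then $Z$ maximizes $f+g$, where $f=G(p;\cdot,k)$ and $g=G(\cdot,k;q)$.

Write $h^a=h^a_k$. Let $\tilde h^a$ be the mirror image objects built from the levels above $k$. Thus the family $(\tilde h^a(-\,\cdot))_a$ is an independent copy of $(h^a)_a$, modulo constants. The process $S=h^1+\tilde h^1$ is a driftless Brownian motion of variance $2$. Let $S'$ be its analogue for $B'$.

Call an interval $J=[J_-,J_+]$ \emph{$\mu$-split} if $h^{1+\mu}-h^{1-\mu}$ or $\tilde h^{1+\mu}-\tilde h^{1-\mu}$ is not constant on $J$. By \eqref{eq:left} and Lemma~\ref{lem:sup}, this has probability at most $C\mu|J|^{1/2}$ when $\mu^2|J|\le1$.

\subsection{Reduction to Busemann functions}
\begin{lemma}\label{lem:reduce}
For each $\beta>0$ there are $R,\zeta>0$ such that the following has probability at least $1-\beta$ for large $n$. We have $|Z|\le RL$, and $Z$ maximizes $S$ on $[Z-2\zeta L,Z+2\zeta L]$.
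\end{lemma}
\begin{proof}
Choose $R$ by (L1). By \eqref{eq:cross} and Lemma~\ref{lem:exit}, we can choose $\lambda=\lambda_0L^{-1/2}$, with $\lambda_0$ large, so that with probability at least $1-\beta/3$,
\begin{equation}\label{eq:sand}
h^{1-\lambda}\preceq f\preceq h^{1+\lambda},\qquad\tilde h^{1+\lambda}\preceq g\preceq\tilde h^{1-\lambda}\qquad\text{on }[-(R+2)L,(R+2)L].
\end{equation}
Cover $[-RL,RL]$ by intervals of length $\zeta L$, and enlarge each by $2\zeta L$ on both sides. If an enlarged interval $J$ is not $\lambda$-split, then $f+g-S$ is constant on $J$. It remains to show that $Z$ is unlikely to lie in a split interval.

Put $S^\pm=h^{1\pm\lambda}+\tilde h^{1\mp\lambda}$. If $Z\in J$ and \eqref{eq:sand} holds, then
\[
\sup_{[J_--L,J_-]}S^+-S^+(J_-)\le\osc_JS^+,\qquad\sup_{[J_+,J_++L]}S^--S^-(J_+)\le\osc_JS^-.
\]
By \eqref{eq:right}, the increments of $h^{1+\lambda}$ to the left of $J_-$ are independent of the increments of both $h^{1\pm\lambda}$ to its right. By \eqref{eq:left}, the increments of $h^{1-\lambda}$ to the right of $J_+$ are independent of the increments of both to its left. The mirror statements hold for $\tilde h$. Thus three collections are independent: the increments of $S^+$ left of $J$, those of all four functions on $J$, and those of $S^-$ right of $J$.

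By Lemma~\ref{lem:sup} and the Cauchy--Schwarz inequality, the probability that \eqref{eq:sand} holds, $Z\in J$ and $J$ is split is at most
\[
C(\lambda_0)L^{-1}\E\big[\osc_JS^+\,\osc_JS^-\,;\,J\text{ is $\lambda$-split}\big]\le C(\lambda_0)\zeta^{5/4}.
\]
Sum over the $O(R/\zeta)$ intervals and take $\zeta$ small.
\end{proof}

\subsection{One scale}
Fix $\zeta$ and a small $\eta\le\zeta/10$. Let $\delta/2\le w\le\eta L$, let $J$ be an interval of length $3w$, and set
\[
\rho=w/L,\qquad\mu=w^{-1/2}\rho^{1/20},\qquad H=w^{1/2}\rho^{1/20}.
\]
Note that $\mu$ is uniformly small when $\eta$ is small. Define the events
\begin{itemize}
\item $\mathsf M$: the maximum of $S$ over the $\zeta L$-neighborhood of $J$ is attained in $J$;
\item $\mathsf T$: two points of $J$ at distance at least $w$ both have $S\ge\max_JS-2H$;
\item $\mathsf S$: $J$ is $\mu$-split;
\item $\mathsf X$: $J$ is not $\mu$-split, but $\osc_J(S-S')>2H$.
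\end{itemize}

\begin{lemma}\label{lem:scale}
We have $\bP(\mathsf M\cap\mathsf T)+\bP(\mathsf M\cap\mathsf S)+\bP(\mathsf X)\le C(\zeta,\theta_0)\rho^{1+1/40}$.
\end{lemma}
\begin{proof}
\emph{Twin peaks.} Given the increments on $J$, the event $\mathsf M$ consists of two independent conditions, one on each side of $J$. By Lemma~\ref{lem:sup}, each has probability at most $C(\zeta L)^{-1/2}\osc_JS$.

Cut $J$ into twelve equal pieces. On $\mathsf T$, two pieces separated by a third have maxima within $2H$ of each other. The increment across the separating piece is an independent Gaussian of variance $w/2$, so $\bP(\mathsf T)\le C\rho^{1/20}$. The Cauchy--Schwarz inequality gives the bound on $\mathsf M\cap\mathsf T$.

\emph{Splitting.} The event $\mathsf S$ is a union of four events, in which $h^{1\pm\mu}-h^1$ or $\tilde h^{1\pm\mu}-\tilde h^1$ is not constant on $J$. By \eqref{eq:left}, \eqref{eq:right} and reflection, it suffices to treat $h^{1+\mu}-h^1$. Realize $h^1=W^1$ as in \eqref{eq:left} and put $V=W^{1+\mu}-W^1$. The event becomes
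\[
\Big\{\max_JV>\sup_{x\le J_-}V(x)\Big\}.
\]
Given the increments on $J$, it has probability at most $C\mu\osc_JV$ by Lemma~\ref{lem:sup}. It is increasing in the path $(W^1(x)-W^1(J_-))_{x\le J_-}$, whereas the left condition in $\mathsf M$ is decreasing in that path. The other randomness entering these two events, $W^{1+\mu}$ and $\tilde h^1$ respectively, is independent. By the Harris inequality they are negatively correlated. Therefore
\[
\bP(\mathsf M\cap\mathsf S)\le C\mu(\zeta L)^{-1}\E\big[(\osc_JS)^2\osc_JV\big]\le C(\zeta)\rho^{1+1/20}.
\]

\emph{The perturbation.} Let $K=\lceil w^{3/2}\rho^{-1/5}\rceil$ and $x_\pm=J_--K\pm\mu K/2$. Put $G_\pm=G(x_\pm,k-K;\cdot,k)$. We have $\mu K\ge w\rho^{-3/20}$ and $\mu K^{1/3}\ge\rho^{-1/60}$. By Lemma~\ref{lem:exit} and \eqref{eq:cross}, except with probability $Ce^{-c\rho^{-1/20}}$,
\[
G'_-\preceq(h^1)'\preceq G'_+,\qquad h^{1-\mu}\preceq G_-\preceq G_+\preceq h^{1+\mu}\qquad\text{on }J.
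\]
If $J$ is not split, then $G_\pm-h^1$ is constant on $J$. Every increment of $(h^1)'-h^1$ on $J$ then lies between the corresponding increments of $G'_--G_-$ and $G_+'-G_+$.

Take a grid in $J$ of mesh $w\rho$. We have $\epsilon K\le C\theta_0w\rho^{3/10}$. By Lemma~\ref{lem:gauss}(a), $|G'_\pm-G_\pm|\le H/4$ at every grid point, except with probability $C\rho^{-1}e^{-c\rho^{-1/5}}$. Up to a smaller exceptional probability, the Brownian motions $h^1(z)-z$ and $(h^1)'(z)-z$ oscillate by at most $H/8$ on every grid interval. Hence $\osc_J((h^1)'-h^1)\le H$. The same argument applies to $\tilde h^1$, and the bound on $\mathsf X$ follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:miss}]
Apply Lemma~\ref{lem:reduce} to both $(Z,S)$ and $(Z',S')$, with common $R$ and $\zeta$. Suppose that both conclusions hold and $\delta<|Z-Z'|<\eta L$. Choose a dyadic $w$ with $w\le|Z-Z'|<2w$. Both points lie in one of $O(R/\rho)$ intervals $J=[iw,(i+3)w]$, and $\mathsf M$ holds for this $J$. Since $S'(Z')\ge S'(Z)$,
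\[
0\le S(Z)-S(Z')\le\osc_J(S-S').
\]
So one of $\mathsf T,\mathsf S,\mathsf X$ occurs. Summing Lemma~\ref{lem:scale} over $i$ and $w$ bounds the probability in the proposition by $2\beta+C(R,\zeta,\theta_0)\eta^{1/40}$. Let $\eta\to0$ and then $\beta\to0$.
\end{proof}

\section{Proof of Proposition~\ref{pro:mix}}\label{sec:mix}
By Theorem~\ref{thm:conv}(ii), it suffices to treat $X=\cL(0,0;0,1)$. Let $\Pi=\lim_{\theta\to\infty}U^\theta$. This is a Markov operator and an orthogonal projection. It factorizes over time intervals and commutes with the symmetries in Theorem~\ref{thm:conv}(ii). We must show that $\Var(\Pi X)=0$.

Cut $[0,1]$ into slabs $I_k=[t_k,t_{k+1}]$ of length $\tau$. Write $U_k^\theta$ and $\Pi_k$ for the operators acting in $I_k$ only. The martingale increments $V_k=\E[X\mid\mathcal F_{[0,t_{k+1}]}]-\E[X\mid\mathcal F_{[0,t_k]}]$ satisfy
\begin{equation}\label{eq:mart}
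\Var(\Pi X)=\sum_k\|\Pi V_k\|^2\le\sum_k\|\Pi_{<k}V_k\|^2.
\end{equation}
We first control the part of $\Pi_{<k}V_k$ that the dynamics in $I_k$ forgets. Let $Q_k=\Pi_{<k}\otimes(1-\Pi_k)\otimes\E_{>k}$, where $\E_{>k}$ averages over the later slabs. Then $Q_kX=(1-\Pi_k)\Pi_{<k}V_k$.

\begin{lemma}\label{lem:Q}
As $\tau\to0$, we have $\sum_k\|Q_kX\|^2\to0$.
\end{lemma}
\begin{proof}
The $Q_k$ are mutually orthogonal projections with $Q_k\Pi=0$ and $Q_kU^\theta=Q_kU_k^\theta$. Hence $Q_kX=Q_k(U^\theta-\Pi)X+Q_k(1-U_k^\theta)X$, and
\[
\sum_k\|Q_kX\|^2\le2\|(U^\theta-\Pi)X\|^2+2\sum_k\|(1-U_k^\theta)X\|^2.
\]
We have $(1-U_k^\theta)^2=2(1-U_k^\theta)-(1-U_k^{2\theta})$. By (P3), the last sum tends to $2\theta-2\theta=0$. Now let $\theta\to\infty$.
\end{proof}

\subsection{Localization in a slab}
In this subsection the slab is $[0,1]$. We consider continuous data $\bb=(f,g)$ with $f,g\to-\infty$ at $\pm\infty$ and $X_\bb\in L^4$. For $j\in\Z$ define the roughness and the gap by
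\[
r_j=1+\sup_x\frac{\max\{f(x)-f(j),\,g(x)-g(j)\}}{1+|x-j|},\qquad d_j=\sup(f+g)-(f+g)(j).
\]
With universal constants fixed in the next proof, put
\[
\bar w_j=Cr_j^2e^{-c(d_j-Cr_j^2)_+},\qquad e_j=\bar w_j\one\{r_j>M\}+\min\{\beta,\bar w_j\}.
\]
For an integer $N$, let $p_\infty$ be the probability that $X_\bb$ is unchanged when the paths are required to meet $\{|x|\ge N\}$. Put $w_\infty=C\|X_\bb-\E X_\bb\|_4\,p_\infty^{1/4}$.

\begin{lemma}\label{lem:local}
For all $M\ge1$ and $\beta>0$, there are $C_1$ and vectors $\Psi_j$ in the range of $1-\Pi$ with the following properties. For all $V$, we have $\sum_j\langle V,\Psi_j\rangle^2\le C_1\|V\|^2$. With $w_j(\bb)=\langle X_\bb,\Psi_j\rangle+e_j$, for all $N$ and all data $\bb,\bc$,
\[
\Cov(X_\bb,X_\bc)\le\sum_{|j|\le N}w_j(\bb)w_j(\bc)+w_\infty(\bb)w_\infty(\bc).
\]
\end{lemma}
\begin{proof}
Approximate $\bb$ from below by generic finite data with rational supports, as in Section~\ref{sec:main}. We may arrange that both supports contain a point $x^*$ where the approximating data sum to at least $\sup(f+g)-1$. We work with these approximations, keeping $r_j$ and $d_j$ as defined from $\bb$, and pass to the limit at the end.

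\emph{Influences.} Divide the prelimiting noise into the blocks $\{(z,i):2jL\le z-i<2(j+1)L\}$ for $|j|\le N$, and one block containing the rest. Let $\hat X$ be the value of $X_\bb$ after one block is resampled. The influence of that block is $\frac12\E(X_\bb-\hat X)^2=\E(X_\bb-\hat X)_+^2$. Revealing the blocks one at a time, Jensen's inequality bounds the second moment of each martingale increment by the influence. Let $\iota_j^2$ be the upper limit in $n$ of the influence of block $j$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:inf}
\Cov(X_\bb,X_\bc)\le\sum_{|j|\le N}\iota_j(\bb)\iota_j(\bc)+\iota_\infty(\bb)\iota_\infty(\bc).
\end{equation}
The inequality $X_\bb>\hat X$ requires the geodesic to meet the block. For the last block, the Cauchy--Schwarz inequality therefore bounds $\iota_\infty$ by $w_\infty$ in the limit.

Let $\mathsf E_j$ be the event that $\gamma_\bb$ meets $[j,j+1]$, and let $p_j=\bP(\mathsf E_j)$. Let $x,y$ be the endpoints of $\gamma_\bb$. By (L2) and translation invariance, there are variables $\xi,\xi'$ with uniformly exponential tails such that
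\begin{align*}
X_\bb&\le(f+g)(j)+Cr_j^2+\xi-\tfrac14\big(|x-j|^2+|y-j|^2\big)\quad\text{on }\mathsf E_j,\\
X_\bb&\ge(f+g)(j)+d_j-\xi'.
\end{align*}
The second bound uses the geodesic from $x^*$ to $x^*$, and it holds for $\hat X$ as well. Consequently, on $\mathsf E_j$,
\begin{equation}\label{eq:meet}
d_j+\tfrac14\big(|x-j|^2+|y-j|^2\big)\le Cr_j^2+\xi+\xi',
\end{equation}
and $\iota_j\le Cr_j^2p_j^{1/4}\le\bar w_j$.

\emph{Detecting the geodesic.} Suppose that $r_j\le M$ and $\iota_j>\beta$. Then $p_j\ge p$ for some $p=p(M,\beta)>0$. By \eqref{eq:meet}, there is $R=R(M,\beta)$ such that both endpoints of $\gamma_\bb$ lie within $R$ of $j$ with probability at least $p/2$.

By (L3), we can choose deterministic $u_1,\dots,u_m$, from time $0$ to time $1$, for which the following has probability at least $1-p/4$. Every geodesic with rational endpoints in $[-R,R]$ has overlap at least $1/2$ with some $\gamma_{u_i}$. Write $u_i+j$ for the spatial translate, and let $Y_j=\sum_i\cL(u_i+j)$. Then
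\[
\sum_i\E\cO(\gamma_\bb,\gamma_{u_i+j})\ge p/8.
\]
We have $\df(\bb)\le\theta$. The defect of each $u_i$ is $o(\theta)$ as $\theta\to0$, by Lemmas~\ref{lem:gauss}(b) and~\ref{lem:overlap}. Hence \eqref{eq:def} gives a small $\theta=\theta(M,\beta)$ with $\langle X_\bb,(1-U^\theta)Y_j\rangle\ge\theta p/16$.

Since $\rD G\ge0$, Lemma~\ref{lem:gauss}(c) shows, for arbitrary data, that
\begin{equation}\label{eq:pos}
0\le\langle X_\bb,(1-U^\theta)Y_j\rangle\le\langle X_\bb,(1-\Pi)Y_j\rangle\le\Cov(X_\bb,Y_j).
\end{equation}
Take $\Psi_j=C_2(1-\Pi)Y_j$ with $C_2=C_2(M,\beta)$ large. In the present case $\iota_j\le CM^2\le\langle X_\bb,\Psi_j\rangle$. In all other cases $\iota_j\le e_j$ and $\langle X_\bb,\Psi_j\rangle\ge0$. So \eqref{eq:inf} gives the covariance bound.

Finally, for a fixed point-to-point passage time, (L2) gives $\iota_j\le Cp_j^{1/4}\le Ce^{-c|j|}$. By \eqref{eq:inf} with $N\to\infty$ and \eqref{eq:pos}, $0\le\langle\Psi_i,\Psi_j\rangle\le Ce^{-c|i-j|}$. Schur's test provides $C_1$.
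\end{proof}

\subsection{The wedge estimate}
Fix $t_0>0$ and consider a slab $I_k\subset[t_0,1-t_0]$. Put $\ell=\tau^{2/3}$ and $N=\lceil\ell^{-1}\log\tau^{-1}\rceil$. Rescaling the slab to unit length turns $\ell^{-1/2}X$ into $X_\bb$, with the independent data
\[
f(x)=\ell^{-1/2}\cL(0,0;\ell x,t_k),\qquad g(x)=\ell^{-1/2}\cL(\ell x,t_{k+1};0,1).
\]
We write $\bP_g$ and $\E_g$ for averages over $g$ alone.

\begin{lemma}\label{lem:wedge}
There are $c,C$ depending only on $t_0$ such that, for small $\tau$ and all $r,D\ge1$,
\[
\sum_{|j|\le N}\big\|\bP_g(r_j\ge r,\ d_j\le D)\big\|_2^2\le C\ell^{1/2}D^{20}e^{-cr}.
\]
\end{lemma}
\begin{proof}
Let $g'$ be an independent copy of $g$, and let $d_j'$ be the gap of $(f,g')$. The $j$th term is at most $\bP(r_j\ge r,\ d_j\le D,\ d_j'\le D)$. Put $m=j\ell$, so that $|m|\le2\log\tau^{-1}$.

For dyadic $s\ge1$, let $\mathsf R_s$ be the event that $f(x)-f(j)$ or $g(x)-g(j)$ exceeds $rs/5$ for some $|x-j|\le s$. If $r_j\ge r\ge2$, then some $\mathsf R_s$ occurs. For $r<2$, we use only $s=1$ and let $\mathsf R_1$ be the sure event.

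By (L4), $\bP(\mathsf R_s)\le Ce^{-cr^2s}$ for $s\le1/\ell$. By (L2), the union over $s>1/\ell$ has probability at most $Ce^{-cr\ell^{-1/3}}$. Thus $\bP(r_j\ge r)\le Ce^{-cr}$, which proves the lemma when $D\ge\ell^{-1/10}$. These bounds also show that the scales $s>\ell^{-1/2}$ contribute at most $C\ell^2e^{-cr}$ to each term.

Now let $D\le\ell^{-1/10}$ and $s\le\ell^{-1/2}$. By (L4), at the cost of a constant factor we may replace $f,g,g'$ on $[j-1/\ell,j+1/\ell]$ by independent Brownian motions. In the original units, $f+g$ and $f+g'$ then have a common drift $b$ with $c|m|-C\le|b|\le C(1+|m|)$.

Condition on the increments on $[j-s,j+s]$, and let $\Omega$ be the sum of the three oscillations there. On each side of this interval, both $f+g$ and $f+g'$ must rise by at most $D+\Omega$ over a distance $1/(2\ell)$. Apply Lemma~\ref{lem:cone} in the original units, with $y=\ell^{1/2}(D+\Omega)$. The conditional probability is at most $Cy^3e^{-cm^2+C(1+|m|)y}$. By the Cauchy--Schwarz inequality,
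\[
\bP(\mathsf R_s,\ d_j\le D,\ d'_j\le D)\le C\ell^{3/2}(D+s^{1/2})^3e^{-cm^2}e^{-cr^2s}.
\]
Sum over $s$ and $j$, using $\sum_je^{-c(j\ell)^2}\le C/\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:mix}]
Decompose $e_j$ according to the integer parts of $r_j$ and $d_j$. Minkowski's inequality and Lemma~\ref{lem:wedge} give
\begin{equation}\label{eq:e}
\sum_{|j|\le N}\|\E_ge_j\|_2^2\le\ell^{1/2}\varepsilon(M,\beta),
\end{equation}
where $\varepsilon(M,\beta)\to0$ as $M\to\infty$ and $\beta\to0$. This last limit follows from dominated convergence, since
\[
\sum_{r,D\ge1}r^2e^{-c(D-Cr^2)_+}D^{10}e^{-cr/2}<\infty.
\]
By (L2), $\E p_\infty$ is smaller than every power of $\tau$, and hence so is $\E w_\infty^2$.

Let the pasts $f,f'$ be coupled by $\Pi_{<k}$, and let the futures $g,g'$ be independent. With the covariance taken over the slab,
\[
\|\Pi_{<k}V_k\|^2=\ell\,\E\Cov\big(X_{(f,g)},X_{(f',g')}\big)\le\ell\sum_{|j|\le N}\|\Pi_{<k}\E_gw_j\|^2+\ell\,\E w_\infty^2,
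\]
by Lemma~\ref{lem:local}. The vector $\Psi_j$ lies in the range of $1-\Pi_k$. Therefore
\[
\ell^{1/2}\,\Pi_{<k}\E_g\langle X_\bb,\Psi_j\rangle=\langle Q_kX,\Psi_j\rangle,
\]
where the inner products are over the slab. Using the first property of the $\Psi_j$, the bound \eqref{eq:e} and $\ell^{3/2}=\tau$, we obtain
\[
\|\Pi_{<k}V_k\|^2\le2C_1\|Q_kX\|^2+2\tau\varepsilon(M,\beta)+O(\tau^2).
\]
Sum over the slabs in $[t_0,1-t_0]$ and use Lemma~\ref{lem:Q}. For the other slabs, use $\|\Pi_{<k}V_k\|\le\|V_k\|$. Letting $\tau\to0$ in \eqref{eq:mart} gives
\[
\Var(\Pi X)\le2\varepsilon(M,\beta)+\Var\big(\E[X\mid\mathcal F_{[0,2t_0]}]\big)+\E\Var\big(X\mid\mathcal F_{[0,1-2t_0]}\big).
\]
First let $M\to\infty$ and $\beta\to0$. Then let $t_0\to0$; the last two terms vanish by continuity of $\cL$ and martingale convergence.
\end{proof}

\appendix
\section{Results on Brownian motions}
The first lemma follows from the explicit law of the running maximum.

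\begin{lemma}\label{lem:sup}
Let $W$ be a Brownian motion of variance $2$ with drift $b$, started at $0$. If $|b|\le b_0T^{-1/2}$, then $\bP(\sup_{[0,T]}W\le y)\le C(b_0)yT^{-1/2}$. If $b<0$, then $\bP(\sup_{[0,\infty)}W\le y)\le|b|y$.
\end{lemma}

\begin{lemma}\label{lem:cone}
Let $W,W'$ be Brownian motions started at $0$, each with variance $4$ and drift $b$, and with covariance $2$. Put $P_b(y)=\bP(W,W'\le y\text{ on }[0,1/2])$. Then
\[
P_b(y)P_{-b}(y)\le Cy^3e^{-cb^2+C|b|y}.
\]
\end{lemma}
\begin{proof}
For $b=0$, a linear map turns the event into survival of a standard planar Brownian motion in a wedge of angle $2\pi/3$. The probability of surviving until time $T$, or until displacement $T^{1/2}$, is at most $C(yT^{-1/2})^{3/2}$ \cite{Spi}.

Let $b\ge0$. The Girsanov density at time $1/2$ is $\exp(b(W+W')/6-b^2/12)$, so $P_b(y)\le Cy^{3/2}e^{by/3-b^2/12}$. For the drift $-b$, stop at time $T=(2+b)^{-2}$ or at displacement $T^{1/2}$, whichever comes first. The density is bounded up to that time, so $P_{-b}(y)\le C((2+b)y)^{3/2}$. Multiply the two bounds.
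\end{proof}

\section{Tail bounds}
The next proof is the argument of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}, written for the Brownian model.

\begin{lemma}\label{lem:exit}
Let $a\in[1/2,2]$, $K=k-j$ and $1\le z\le cK^{1/3}$. With probability at least $1-2e^{-cz^3}$, all exit points in \eqref{eq:bus} lie within $zK^{2/3}$ of $y-K/a^2$.
\end{lemma}
\begin{proof}
Let $y\ge0$, and let $W$ be a standard Brownian motion independent of the levels above $j$. Let $h^{a,b}$ be the value at $(y,k)$ of the solution of \eqref{eq:bus} with initial data $W(x)+ax$ for $x\le0$ and $W(x)+bx$ for $x\ge0$. Apply Girsanov's theorem on $[0,y]$ and use the law of $h^a_k(y)-h_j^a(y)$. This gives
\[
\E e^{(a-b)h^{a,b}}=e^{\Lambda(a)-\Lambda(b)},\qquad\Lambda(a)=a^2y/2+K\log a.
\]
Put $\kappa=c_1zK^{-1/3}$ with $c_1$ small. If $h^{a,a}$ has an exit point $\ge0$, then $h^{a+2\kappa,a+\kappa}=h^{a,a+\kappa}$. By the Cauchy--Schwarz inequality, this has probability at most
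\[
\E e^{\frac\kappa2(h^{a+2\kappa,a+\kappa}-h^{a,a+\kappa})}\le e^{\frac12(\Lambda(a+2\kappa)-2\Lambda(a+\kappa)+\Lambda(a))}.
\]
For $y=K/a^2-zK^{2/3}$, we have $\Lambda''\le-zK^{2/3}/2$ on $[a,a+2\kappa]$, so the bound is at most $e^{-cz^3}$.

If $h^{a,a}$ has an exit point $\le0$, then $h^{a-\kappa,a-2\kappa}=h^{a-\kappa,a}$. In the same way, this has probability at most $e^{-\frac12(\Lambda(a)-2\Lambda(a-\kappa)+\Lambda(a-2\kappa))}$, which is at most $e^{-cz^3}$ for $y=K/a^2+zK^{2/3}$. Translation invariance finishes the proof.
\end{proof}

\begin{lemma}\label{lem:long}
For each $u$ and $\beta>0$ there is $M$ such that, with probability tending to one, the segments of $\Gamma_u$ longer than $M$ have total length at most $\beta n$.
\end{lemma}
\begin{proof}
Suppose their total length exceeds $\beta n$. There are $m\le Cn/M$ such segments. Shrinking them to integer endpoints leaves total length at least $\beta n-2m$. The number of possible lists of shrunken segments is at most $\exp(CnM^{-1}\log M)$.

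For a fixed list, let $Y$ be the largest weight of a path containing it. This is a sum of centered Brownian increments and $m+1$ passage times. By \eqref{eq:bus} with $a=1$, we have $\E G(x,j;y,k)\le(y-x)+(k-j)$. Hence
\[
\E Y\le2|u|n-\beta n+3m+o(n)\le2|u|n-\beta n/2
\]
for large $M$ and $n$. Gaussian concentration gives $\bP(Y\ge2|u|n-\beta n/4)\le e^{-c\beta^2n}$. For large $M$ this beats the number of lists. Since the weight of $\Gamma_u$ is $2|u|n+o(n)$ in probability, the lemma follows.
\end{proof}

\end{document}
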